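\documentclass[12pt]{amsart}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Cubes with dyadic radii]{A doubly logarithmic weak type $(1,1)$ bound
for the centered maximal function over cubes with dyadic radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract} We prove that the weak type $(1,1)$ constant of the centered
maximal operator over cubes in $\mathbb R^d$ with dyadic radii is
$O(\log\log d)$, improving the known bound $O(\log d)$. We do not decide
whether the constants are bounded.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be the centered maximal operator over cubes in $\mathbb R^d$, and let
$M_{\rm dy}$ be the operator obtained by allowing only the radii $2^k$,
$k\in\mathbb Z$ (see (\ref{max}) below). The cubes in $M_{\rm dy}$ are centered
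at the point under consideration, so this is not the martingale maximal function
of the dyadic grid. For $p>1$ both operators have $L^p$ bounds independent of
$d$. For $M_{\rm dy}$ this goes back to J. Bourgain \cite{Bou1} and A. Carbery
\cite{Ca}, and for $M$ it was proved by Bourgain \cite{Bou2}.

Less is known when $p=1$. E. M. Stein and J. O. Str\"omberg \cite{StSt} proved
that the weak type $(1,1)$ constant is $O(d\log d)$ for the balls of any norm,
and raised the question of bounds uniform in $d$. For euclidean balls their
estimate $O(d)$ has recently been lowered to $O(\sqrt d\log d)$ by D. Spector
and C. B. Stockdale \cite{SpSt}, and to $O(\log\log d)$ by Z. Wang, J. Yu,
F. Zhang, X. Zhang and S. Zhao \cite{W}. Both results depend on the relation
between euclidean balls and the heat semigroup. For cubes, J. M. Aldaz \cite{A}
showed that the constants of $M$ are unbounded. G. Aubrun \cite{Au} gave a rate,
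and A. S. Iakovlev and J. O. Str\"omberg \cite{IS} obtained the lower bound
$cd^{1/4}$. These examples use many radii of comparable size, and say nothing
about $M_{\rm dy}$. The best estimate for $M_{\rm dy}$ that we know of is
$O(\log d)$. It holds for every norm (M. T. Men\'arguez and F. Soria \cite{MS})
and, more generally, in microdoubling metric measure spaces, where its order
cannot be improved (A. Naor and T. Tao \cite{NT}). It can be obtained by
reducing to about $\log d$ consecutive radii and adding their contributions.

Here we show that, for cubes, $N$ dyadic radii cost only $O(\log N)$, in every
dimension. Consequently, for $d\ge3$,
$$
\lambda\,|\{M_{\rm dy}f>\lambda\}|\le C\,(\log\log d)\,\|f\|_1 ,
$$
with $C$ an absolute constant. The base $2$ may be replaced by any $a>1$ having
a power that is an integer, with $C$ depending on $a$. This falls short of
answering the Stein--Str\"omberg question for $M_{\rm dy}$, since we prove
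neither a uniform bound nor a lower bound tending to infinity.

The proof starts from the fact that a cube is tiled by cubes of half its size,
so the dyadic averages of $f$ evolve according to a symmetric random walk with
time dependent steps. Doob's inequality bounds the measure of the paths that
meet a level set. We compare this with the measure of the level set itself by
the second moment method, familiar from hitting estimates for Markov chains
(see \cite{BPP}). The second moment is estimated by a dyadic splitting in the
style of Rademacher and Menshov, together with a theorem of G.-C. Rota \cite{R}
and bounds for products of Dirichlet kernels. Bounds of a similar kind were
used for discrete cubes in \cite{BMSW}.

\section{Notation and results}

Write $Q(x,r):=x+[-r,r]^d$. For $f\in L^1(\mathbb R^d)$ and a countable set
$R\subset(0,\infty)$, define
\begin{equation}\label{max}
A_rf(x):=\frac1{(2r)^d}\int_{Q(x,r)}f(y)\,dy,\qquad
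M_Rf:=\sup_{r\in R}A_r|f|.
\end{equation}
Let $c_d(R)$ be the least constant such that
$\lambda|\{M_Rf>\lambda\}|\le c_d(R)\|f\|_1$ for all $f$ and all $\lambda>0$,
with $c_d(\emptyset):=0$. Then $c_d(tR)=c_d(R)$ for $t>0$,
$c_d(R\cup R')\le c_d(R)+c_d(R')$, and $c_d(R)$ is the supremum of $c_d(R')$
over the finite subsets $R'$ of $R$.

An integer $q\ge2$ is fixed throughout, the dyadic case being $q=2$. The letter
$C$ denotes constants that depend only on $q$. For $K\subset\mathbb Z$ we put
$q^K:=\{q^k:k\in K\}$, and we set
$$
\ell:=\lceil\log_q(4d)\rceil .
$$

The first two propositions are known, and we include their short proofs. The
first is, up to constants, a special case of the localization theorem of Naor
and Tao \cite{NT}, and the use of a random partition is theirs.

\begin{proposition}\label{local}
Let $K\subset\mathbb Z$, and suppose that $c_d(q^{K\cap J})\le w$ whenever $J$
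consists of $\ell$ consecutive integers. Then $c_d(q^K)\le18(1+w)$.
\end{proposition}

\noindent{\em Proof.} We may assume that $K$ is finite. For
$t\in\{0,\ell,2\ell\}$ and $m\in\mathbb Z$, let
$$
\rho_m:=q^{3\ell m+t},\qquad
J_m:=\mathbb Z\cap[3\ell m+t-2\ell,\ 3\ell m+t-\ell).
$$
As $t$ and $m$ vary, the sets $J_m$ cover $\mathbb Z$. Thus it suffices to fix
$t$, assume that $K\subset\bigcup_{m_0\le m\le m_1}J_m$, and prove the bound
$6(1+w)$. Note that
\begin{equation}\label{scales}
4d\,\rho_{m-1}\le q^k\le\frac{\rho_m}{4d}\qquad(k\in J_m).
\end{equation}

Let $f\ge0$ and $E:=\{M_{q^K}f>3\lambda\}$. For $x\in E$, let $k(x)$ be the
least $k\in K$ with $A_{q^k}f(x)>3\lambda$, and define $m(x)$ by
$k(x)\in J_{m(x)}$. Given $z\in[0,\rho_{m_1})^d$ and $m_0-1\le m\le m_1$, let
$\mathcal D_m$ be the partition of $\mathbb R^d$ into the cubes
$z+\rho_m(v+[0,1)^d)$, $v\in\mathbb Z^d$. These partitions are nested. Call
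$x\in E$ {\em good} if $Q(x,q^{k(x)})$ lies in one cube of $\mathcal D_{m(x)}$.
When $z$ is chosen uniformly, (\ref{scales}) shows that each $x\in E$ is good
with probability at least $(1-\frac1{2d})^d\ge\frac12$. Fix $z$ so that the
good points have measure at least $|E|/2$.

Among the cubes of these partitions on which the mean of $f$ exceeds $\lambda$,
select the maximal ones. They are disjoint, and their union $U$ satisfies
$|U|\le\|f\|_1/\lambda$. Let $f_m$ be the restriction of $f$ to the selected
cubes of $\mathcal D_m$, so $\sum_m\|f_m\|_1\le\|f\|_1$.

Suppose that $x\notin U$ is good, and write $k=k(x)$, $m=m(x)$. The cube of
$\mathcal D_m$ containing $Q(x,q^k)$ has mean at most $\lambda$, and so do its
ancestors. Hence each cube of $\mathcal D_{m-1}$ that meets $Q(x,q^k)$ is either
selected or has mean at most $\lambda$. All these cubes lie in
$Q(x,q^k+\rho_{m-1})$, so by (\ref{scales}),
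$$
3\lambda<A_{q^k}f(x)\le A_{q^k}f_{m-1}(x)+\Big(1+\frac1{4d}\Big)^d\lambda
\le A_{q^k}f_{m-1}(x)+2\lambda .
$$
It follows that
$$
\frac{|E|}2\le|U|+\sum_{m=m_0}^{m_1}|\{M_{q^{K\cap J_m}}f_{m-1}>\lambda\}|
\le(1+w)\frac{\|f\|_1}\lambda ,
$$
which is the required bound at the level $3\lambda$. \qed

\medskip

The next statement combines Doob's inequality with Rota's theorem \cite{R}. Let
$\eta_1,\dots,\eta_n$ be independent, symmetric, finitely valued random vectors
in $\mathbb R^d$, defined on a probability space $(\Omega,P)$. Give
$\mathbb R^d\times\Omega$ the measure $\tau:=dx\times P$, and for $0\le j\le n$
put
$$
X_j:=x+\eta_1+\dots+\eta_j,\qquad S_jg(x):=\mathbb E\,g(x+\eta_1+\dots+\eta_j).
$$
Under $\tau$, the law of each $X_j$ is Lebesgue measure.

\begin{proposition}\label{rota}
For $g\ge0$ let $g^*:=\max_j\,(S_jg)(X_j)$. Then
$\lambda\,\tau(g^*>\lambda)\le\|g\|_1$. Moreover, every $g\in L^2(\mathbb R^d)$
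satisfies $\|\max_j|S_j^2g|\,\|_2\le2\|g\|_2$.
\end{proposition}

\noindent{\em Proof.} Let $g\ge0$, and let $B_j$ be the set where $j$ is the
last index with $(S_jg)(X_j)>\lambda$. The change of variable $x\mapsto X_j$
preserves $\tau$, and $B_j$ depends only on $X_j,\eta_{j+1},\dots,\eta_n$.
Writing $X_0=X_j-\eta_1-\dots-\eta_j$ and using symmetry, we get
$$
\int_{B_j}g(X_0)\,d\tau=\int_{B_j}(S_jg)(X_j)\,d\tau\ge\lambda\,\tau(B_j).
$$
Adding over $j$ gives
$\lambda\,\tau(g^*>\lambda)\le\int_{\{g^*>\lambda\}}g(X_0)\,d\tau$, and the
first claim follows. If $g\in L^2$, then $g^*\in L^2(\tau)$. Integration in
$\lambda$ and the Cauchy--Schwarz inequality yield
$\|g^*\|_{L^2(\tau)}\le2\|g\|_2$. Since
$S_j^2g(x)=\mathbb E\,(S_jg)(X_j)\le\mathbb E\,g^*(x,\cdot)$, Jensen's
inequality proves the second claim for $g\ge0$. In general, apply it to $|g|$.
\qed

\medskip

Let $\nu_k$ be the uniform probability on the centers of the $q^d$ cubes of
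radius $q^k$ that tile $Q(0,q^{k+1})$. Thus the coordinates are independent
under $\nu_k$, and each is uniform on $\{(q-1-2u)q^k:0\le u<q\}$. Let $T_k$ be
convolution with $\nu_k$. For $k\le l$ put $T_{k,l}:=T_kT_{k+1}\cdots T_{l-1}$,
with $T_{k,k}$ the identity. These are commuting, positive, self-adjoint
contractions of $L^2$, and
\begin{equation}\label{evolve}
A_{q^l}=T_{k,l}A_{q^k}.
\end{equation}
The Fourier multiplier of $T_k$ is $\phi_k(\xi):=\prod_{i=1}^dD(q^k\xi_i)$,
where
$$
D(\theta):=\frac1q\sum_{u=0}^{q-1}\cos((q-1-2u)\theta),\qquad
q\,D(\theta)\sin\theta=\sin(q\theta).
$$
That of $T_{k,l}$ is $p_{k,l}:=\phi_k\cdots\phi_{l-1}$. We measure the effect of
the $k$-th step at the frequency $\xi$ by
$$
s_k:=\sum_{i=1}^d\sin^2(q^k\xi_i),\qquad \sigma_k:=\min\{1,\sqrt{s_k}\}.
$$

\begin{proposition}\label{mult}
At every $\xi\in\mathbb R^d$, and for all integers $k\le l$,
\begin{gather}
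\sigma_{k+1}\le q\,\sigma_k,\label{m1}\\
0\le1-p_{k,l}\le q^4\sum_{j=k-1}^{l-2}\sigma_j^2,\label{m2}\\
\sigma_k^2\le q\,(1-\phi_k^2),\label{m3}\\
|p_{k,l}|\,\sigma_k\le q^{3/2}q^{k-l}.\label{m4}
\end{gather}
\end{proposition}

\noindent{\em Proof.} We use $|\sin(m\theta)|\le|m||\sin\theta|$ for
$m\in\mathbb Z$, which gives (\ref{m1}) at once.

Each number $q(q-1-2u)$ is even. Hence $1-D(q\theta)$ is an average of terms
$2\sin^2(m\theta)$ with $m\in\mathbb Z$ and $|m|\le q^2/2$, so it is at most
$\frac12q^4\sin^2\theta$. For numbers $a_i\in[-1,1]$ we have
$1-\prod a_i\le\sum(1-a_i)$. Therefore
$$
1-\phi_k\le\min\{2,\tfrac12q^4s_{k-1}\}\le q^4\sigma_{k-1}^2 .
$$
Applying the same inequality for products to $\phi_k,\dots,\phi_{l-1}$ proves
(\ref{m2}).

Next, $1-D(\theta)^2=q^{-2}\sum_{u,v=0}^{q-1}2\sin^2((u-v)\theta)$. The
$2(q-1)\ge q$ terms with $|u-v|=1$ give
\begin{equation}\label{fejer}
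1-D(\theta)^2\ge\frac2q\sin^2\theta .
\end{equation}
Thus $\phi_k^2\le e^{-2s_k/q}\le e^{-2\sigma_k^2/q}\le1-\sigma_k^2/q$, which is
(\ref{m3}).

In (\ref{m4}) we may assume that $l>k$. Put
$\delta_i:=\prod_{j=k}^{l-1}D(q^j\xi_i)$ and $a_i:=D(q^{l-1}\xi_i)^2$, so
$\delta_i^2\le a_i\le1$. By telescoping and (\ref{fejer}),
$$
q^{2(l-k)}\delta_i^2\sin^2(q^k\xi_i)=\sin^2(q^l\xi_i)
\le q^2\sin^2(q^{l-1}\xi_i)\le q^3(1-a_i).
$$
Multiply by $\prod_{j\ne i}\delta_j^2$ and add over $i$ to obtain
$$
q^{2(l-k)}p_{k,l}^2\,s_k\le q^3\sum_{i=1}^d(1-a_i)\prod_{j\ne i}a_j\le q^3 .
$$
The last sum is at most $1$ because it is the probability that exactly one of
$d$ independent events, of probabilities $1-a_i$, occurs. \qed

\medskip

We now bound the products $T_{k,l}$ when one endpoint is fixed and the other
varies. When the lower endpoint varies, we require a gap between its range and
the upper endpoint.

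\begin{proposition}\label{two}
Let $g\in L^2(\mathbb R^d)$ and $b\in\mathbb Z$.

{\rm i)} If $I'$ is a finite set of integers $l\ge b$, then
$$\Big\|\max_{l\in I'}|T_{b,l}g|\Big\|_2\le C\|g\|_2 .$$

{\rm ii)} If $a<b$ is an integer and $I$ is a set of at most $b-a$ integers
$k<a$, then
$$\Big\|\max_{k\in I}|T_{k,b}g|\Big\|_2\le C\|g\|_2 .$$
\end{proposition}

\noindent{\em Proof.} i) The index $l=b$ contributes at most $\|g\|_2$, so
assume that $l>b$ on $I'$. By Proposition \ref{rota}, applied to steps with laws
$\nu_{b+1},\nu_{b+2},\dots$, the maximum of $|T_{b+1,l}^2T_bg|$ has $L^2$ norm
at most $2\|g\|_2$. The operator $T_{b,l}-T_{b+1,l}^2T_b$ has multiplier
$$
e_l:=p_{b,l}\,(1-p_{b+1,l}).
$$
Put $y_l:=q^{l-b}\sigma_b$. By (\ref{m1}) and (\ref{m2}) we have
$|e_l|\le Cy_l^2$, and by (\ref{m4}) we have $|e_l|\le C/y_l$ if $y_l>0$. The
$y_l$ either all vanish or form a geometric progression of ratio $q$. Hence
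$\sum_le_l^2\le C$ at every $\xi$. We bound the maximum of the differences by
their $\ell^2$ sum and apply Plancherel's theorem.

ii) This time we use Proposition \ref{rota} with the steps in the order
$\nu_{a-1},\nu_{a-2},\dots$. It shows that the maximum of $|T_{k,a}^2T_{a,b}g|$
has $L^2$ norm at most $2\|g\|_2$. The operator $T_{k,b}-T_{k,a}^2T_{a,b}$ has
multiplier
$$
e'_k:=p_{k,b}\,(1-p_{k,a}).
$$
For $k\le j\le b$, (\ref{m4}) gives
$|p_{k,b}|\sigma_j^2\le|p_{j,b}|\sigma_j\le Cq^{j-b}$. Separating the term
$j=k-1$ in (\ref{m2}), we find that
$$
|e'_k|\le C|p_{k,b}|\sigma_{k-1}+C\sum_{j=k}^{a-2}q^{j-b}
\le C|p_{k,b}|\sigma_{k-1}+Cq^{a-b}.
$$
By (\ref{m3}),
$$
p_{k,b}^2\sigma_{k-1}^2\le q\,p_{k,b}^2(1-\phi_{k-1}^2)
=q\,(p_{k,b}^2-p_{k-1,b}^2),
$$
and the sum of the right hand side over all $k<a$ is at most $q$. Therefore
$$
\sum_{k\in I}(e'_k)^2\le C+C(b-a)q^{-2(b-a)}\le C,
$$
and we finish as in i). \qed

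\begin{theorem}\label{main}
Let $q\ge2$ be an integer. There is a constant $C$, depending only on $q$, with
the following properties.

{\rm i)} For every $d\ge1$ and every set $K$ of $N\ge1$ integers,
$$c_d(q^K)\le C\log(N+1).$$

{\rm ii)} For every $d\ge3$,
$$c_d(q^{\mathbb Z})\le C\log\log d .$$
\end{theorem}

\noindent{\em Proof.} Part ii) follows from part i) and Proposition
\ref{local}, since $\log(\ell+1)\le C\log\log d$ for $d\ge3$.

To prove i), write $K=\{k_0<k_1<\dots<k_{N-1}\}$, and fix $\lambda>0$ and a
nonnegative $f\in L^1$. For $k\in K$, let $E_k$ be the set of points $x$ for
which $k$ is the least element of $K$ with $A_{q^k}f(x)>\lambda$. These sets are
disjoint, and their union is $E:=\{M_{q^K}f>\lambda\}$. This set has finite
measure, and we may assume that $|E|>0$. For $I\subset K$ write
$E_I:=\bigcup_{k\in I}E_k$.

Consider the walk of Proposition \ref{rota} whose steps have the laws $\nu_k$,
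$k_0\le k<k_{N-1}$, in increasing order of $k$. Denote by $Y_k:=X_{k-k_0}$ its
position at time $k$, and count the visits to the sets $E_k$ by
$$
Z:=\sum_{k\in K}\chi_{E_k}(Y_k).
$$
Let $g:=A_{q^{k_0}}f$. By (\ref{evolve}), $S_{k-k_0}g=A_{q^k}f$. Hence $Z>0$
implies $g^*>\lambda$, and Proposition \ref{rota} gives
\begin{equation}\label{hit}
\tau(Z>0)\le\frac{\|f\|_1}\lambda .
\end{equation}
Each $Y_k$ is distributed according to Lebesgue measure, and the later steps
are independent of it. Thus
\begin{equation}\label{moments}
\int Z\,d\tau=|E|,\qquad\int Z^2\,d\tau=|E|+2\mathcal E,
\end{equation}
where
$$
\mathcal E:=\sum_{k,l\in K,\ k<l}\langle\chi_{E_k},T_{k,l}\chi_{E_l}\rangle .
$$
We claim that
\begin{equation}\label{energy}
\mathcal E\le C\log(N+1)\,|E|.
\end{equation}
Granting this, the Cauchy--Schwarz inequality, (\ref{hit}) and (\ref{moments})
yield
$$
|E|^2\le\tau(Z>0)\int Z^2\,d\tau\le\frac{\|f\|_1}\lambda\;C\log(N+1)\,|E|,
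$$
and i) follows.

It remains to prove (\ref{energy}). All the terms of $\mathcal E$ are
nonnegative, so a term may be counted more than once. The pairs of consecutive
elements of $K$ contribute at most
$$
\sum_{i=0}^{N-2}|E_{k_i}|^{1/2}|E_{k_{i+1}}|^{1/2}\le|E|.
$$
For the other pairs, given integers $s,j\ge0$, put
$$
I_{s,j}:=\{k_i:\ 0\le i<N,\ \lfloor i/2^s\rfloor=j\}.
$$
Suppose that $0\le i\le i'-2$ and $i'<N$. Let $s$ be the largest integer with
$\lfloor i'/2^s\rfloor-\lfloor i/2^s\rfloor\ge2$. Then $1\le2^s<N$. The
corresponding difference at $s+1$ is at most $1$, so the difference at $s$ is
$2$ or $3$. Hence $(k_i,k_{i'})$ belongs to one of the sets
\begin{equation}\label{blocks}
I_{s,j}\times I_{s,j'},\qquad 1\le2^s<N,\quad j'-j\in\{2,3\}.
\end{equation}

Fix a nonempty set $I\times I'$ of this form, and let $a:=1+\max I$,
$b:=\min I'$. The $2^s$ elements of $I_{s,j+1}$ lie in $[a,b)$, so
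$b-a\ge2^s\ge\#I$. Define
$$
h:=\sum_{l\in I'}T_{b,l}\chi_{E_l}.
$$
The sets $E_l$ are disjoint, so Proposition \ref{two} i) shows that for every
$\psi\in L^2$,
$$
|\langle h,\psi\rangle|\le\int_{E_{I'}}\max_{l\in I'}|T_{b,l}\psi|
\le C|E_{I'}|^{1/2}\|\psi\|_2 .
$$
Thus $\|h\|_2\le C|E_{I'}|^{1/2}$. Since $T_{k,l}=T_{k,b}T_{b,l}$ for $k\in I$
and $l\in I'$, Proposition \ref{two} ii) now gives
\begin{align*}
\sum_{k\in I,\ l\in I'}\langle\chi_{E_k},T_{k,l}\chi_{E_l}\rangle
&=\sum_{k\in I}\int_{E_k}T_{k,b}h
\le\int_{E_I}\max_{k\in I}T_{k,b}h\\
&\le C|E_I|^{1/2}|E_{I'}|^{1/2}\le C(|E_I|+|E_{I'}|).
\end{align*}
For fixed $s$, the blocks $I_{s,j}$ partition $K$, and each occurs in at most
four of the products (\ref{blocks}). So each $s$ contributes at most $C|E|$.
There are at most $1+\log_2N$ values of $s$, and (\ref{energy}) is proved. \qed

\begin{remark} Suppose that $a>1$ and that $a^m=q$ is an integer for some
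$m\in\mathbb N$. Then $\{a^k:k\in\mathbb Z\}$ is the union of $m$ dilates of
$q^{\mathbb Z}$, so its weak type constant is at most $Cm\log\log d$ for
$d\ge3$. By a linear change of variables, all the estimates also hold with the
cube replaced by any parallelepiped centered at the origin.
\end{remark}

\begin{remark} Proposition \ref{local} and Theorem \ref{main} i) give a more
precise bound for subsequences. If no $\ell$ consecutive integers contain more
than $N$ elements of $K\subset\mathbb Z$, then $c_d(q^K)\le C\log(N+1)$. Adding
the contributions of the individual radii would give $CN$ instead.
\end{remark}

\begin{remark} The logarithm in (\ref{energy}) comes from adding over $s$, and
the multipliers give no decay in $s$. Indeed, for $\xi=(\pi q^{-j},0,\dots,0)$
we have $\phi_{j-1}(\xi)=0$, while $\phi_k(\xi)=1$ for all $k>j$. So a frequency
that is removed by one step may be left untouched by an arbitrarily long
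sequence of later steps. On the other hand, the proof of (\ref{energy}) uses
only that the sets $E_k$ are disjoint, and not that they come from the averages
of a positive function. We do not know whether this additional information
leads to a bound independent of $d$.
\end{remark}

\end{document}
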